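\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\vac}{\mathbf 1}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vt}{Vt}

\title{Every commutative algebra with an invariant form\\ is a Griess algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Roitman's 2008 conjecture: every commutative algebra with a symmetric invariant form is the whole weight two space of a vertex algebra $\CC\vac\oplus V_2\oplus V_3\oplus\cdots$, whose weight spaces are finite-dimensional if the algebra is. We characterize the Griess algebras of simple vertex operator algebras of nonzero central charge. In particular the exceptional Jordan algebra occurs at every nonzero central charge; we also show that it never occurs in a unitary vertex operator algebra. As a further application, every linear algebraic group is the full automorphism group of a simple finitely generated vertex operator algebra. For finite groups this answers a question of Griess.
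\end{abstract}

\section{Introduction}

We work over $\CC$. A graded vertex algebra is \emph{OZ} if $V=\CC\vac\oplus V_2\oplus V_3\oplus\cdots$. Its \emph{Griess algebra} is $V_2$ with the product and form
\[
ab=a_{(1)}b,\qquad (a,b)\vac=a_{(3)}b .
\]
The product is commutative, and the form is symmetric and invariant: $(ab,b')=(a,bb')$. We call any algebra with such a product and form \emph{metrized}. The form may be degenerate, and isomorphisms are required to preserve it. A vertex operator algebra (VOA) has in addition a conformal vector $\omega$ and finite-dimensional weight spaces. The Griess algebra of an OZ VOA has unit $e=\omega/2$, the central charge is $8(e,e)$, and the form is nondegenerate if the VOA is simple \cite{Li}.

Every Lie algebra with an invariant form is the weight one space of an affine vertex algebra. This paper solves the corresponding problem in weight two.

\subsection*{Previous results}
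The Monster algebra is the Griess algebra of the moonshine module \cite{FLM}. Lam realized commutative associative algebras and the simple Jordan algebras of types $A,B,C$ \cite{L1,L2}, and Ashihara treated type $D$ \cite{As}. Ashihara and Miyamoto realized the symmetric matrices at every central charge \cite{AM}. Niibori and Sagaki determined when these VOAs are simple \cite{NS}. Zhao described their simple quotients as invariants of free fields and extended the theory to the other Hermitian types \cite{Z1,Z2}. These constructions do not cover the $27$-dimensional exceptional Jordan algebra, the Albert algebra.

The best general result I know is due to Roitman \cite[Theorem 1.1]{Ro}. He showed that a metrized algebra $A$ with nondegenerate form is \emph{contained} in $V_2$ for some simple OZ vertex algebra $V$. He can arrange that $V$ is conformal if $A$ is unital, and that a given finite subgroup of $\Aut A$ acts on $V$. His theorem gives no bound on the dimension of any $V_n$ with $n\ge2$. He conjectured \cite[Conjecture 1.1]{Ro} that one can have $V_2=A$, with finite-dimensional weight spaces when $\dim A<\infty$.

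Dong and Griess proved that the automorphism group of a finitely generated VOA is a linear algebraic group \cite{DG}. Griess asked whether every finite group is the automorphism group of a VOA, preferably of CFT type, and to what extent an OZ VOA is determined by $V_2$ \cite[Topics 4.1 and 9.1]{Gr}. Particular groups have been realized, for example in \cite{FLM,LSY}, and uniqueness is known under additional hypotheses \cite{DGL,JLY}.

\subsection*{New results}

\begin{maintheorem}[Roitman's conjecture]\label{A}
Every metrized algebra $A$ is the Griess algebra of an OZ vertex algebra $V$. If $\dim A<\infty$, then $V$ can be chosen with $\dim V_n<\infty$ for all $n$.
\end{maintheorem}

\begin{maintheorem}\label{B}
Let $A$ be a finite-dimensional metrized algebra with nondegenerate form and unit $e$, and suppose that $c=8(e,e)\ne0$. There are simple OZ VOAs $V^t(A)$, $t\in\CC$, of central charge $c$ such that:
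\begin{enumerate}
\item the Griess algebra of $V^t(A)$ is $A$, and it generates $V^t(A)$;
\item restriction is an isomorphism $\Aut V^t(A)\to\Aut A$;
\item if $\dim A\ge3$, the $V^t(A)$ are pairwise non-isomorphic.
\end{enumerate}
If $\dim A\le2$, there is only one simple OZ VOA satisfying \textup{(1)}.
\end{maintheorem}

Thus, at nonzero central charge, the elementary necessary conditions above characterize the Griess algebras of simple OZ VOAs. Apply Theorem \ref{B} to the Albert algebra with the form $\frac c{24}\tr(ab)$, and to the Monster algebra, whose automorphism group is the Monster \cite{Ti}.

\begin{corollary}
For every $c\neq0$ there is a simple OZ VOA of central charge $c$ whose Griess algebra is the Albert algebra and whose automorphism group is $F_4(\CC)$. There are continuum many simple OZ VOAs of central charge $24$ that are generated by their Griess algebra and have the same Griess algebra and automorphism group as the moonshine module.
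\end{corollary}

The next theorem is the converse of the theorem of Dong and Griess.

\begin{maintheorem}\label{C}
For every linear algebraic group $G$, in particular every finite group, and every $c\ne0$, there is a simple OZ VOA of central charge $c$, generated by its weight two space, whose full automorphism group is isomorphic to $G$.
\end{maintheorem}

Exceptionality of a Jordan algebra does not obstruct the existence of a VOA, but it does obstruct unitarity. Here an OZ VOA is \emph{unitary} if it has a real form $V_\RR$ on which the invariant bilinear form is positive definite. Its real Griess algebra is then $V_\RR\cap V_2$.

\begin{maintheorem}\label{D}
A finite-dimensional Euclidean Jordan algebra embeds in the real Griess algebra of some unitary OZ VOA if and only if it is special. In particular, no unitary OZ VOA has the Albert algebra as its Griess algebra.
\end{maintheorem}

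We make no claim of rationality or $C_2$-cofiniteness. If $A$ is unital with $(e,e)=0$, Theorem \ref{A} applies, but we do not show that $2e$ can be made the conformal vector.

\subsection*{Method}
Zhao \cite{Z1} shows that the algebras of \cite{AM} interpolate orthogonal invariants of free bosons, with the Jordan algebra represented by quadratic fields. We use \emph{quartic} fields in a formal number of free fermions. Their Wick contractions are $4$-regular graphs, to which we are free to assign values. Section \ref{s:eval} chooses values that force the weight two space to be $A$, and Section \ref{s:finite} proves that they give finite-dimensional weight spaces.

Building state spaces from a graph invariant is a known device \cite{Sz,Me}, as is interpolating vertex algebras in the number of fields \cite{Ze,Ri}. Lemma \ref{cross} is a standard fact about minimum cuts \cite{DKL}. The rule that discards crossing cuts was suggested by the fact that a pair of cyclic orders can single out one trivalent tree \cite{CHY}.

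\section{An evaluation of $4$-regular graphs}\label{s:eval}

In Sections \ref{s:eval}--\ref{s:va}, fix a metrized algebra $(B,*,\langle\,,\rangle)$ of any dimension with nondegenerate form, and scalars $t\in\CC$ and $\eta\in\CC^\times$.

\subsection{Diagrams and cuts}
A \emph{diagram} $x$ with a finite set $I$ of \emph{legs} consists of:
\begin{itemize}
\item a finite set $\Vt(x)$ of vertices, each with a label in $B$ and four \emph{ports} numbered $1,\dots,4$;
\item a perfect matching on the set of all ports and legs, whose pairs are called \emph{edges};
\item a finite number of circles without vertices.
\end{itemize}
The number of legs is even. An edge joining two legs is a \emph{strand}. A diagram without legs is \emph{closed}. Gluing diagrams $x,y$ with the same legs gives a closed diagram $x\cup y$. Let $s$ be the diagram consisting of one strand, and put $\hat x=x\cup s$ if $x$ has two legs. Let $[b]$ be the one-vertex diagram with label $b$ whose port $i$ is joined to leg $i$. We also use tensor notation $[b]^{ijkl}$, in which a repeated index denotes an edge.

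For $S\subseteq\Vt(x)$, let $d(S)$ be the number of edges with exactly one end in $S$, including edges that go to legs. It is even. If $n(S,T)$ counts the edges between disjoint sets, then
\begin{equation}\label{submod}
d(S)+d(T)=d(S\cap T)+d(S\cup T)+2n(S\setminus T,T\setminus S).
\end{equation}
A \emph{cut} of a closed diagram is a partition of its vertices into two nonempty sides $S,S^c$; its \emph{size} is $d(S)$. Two cuts \emph{cross} if the four \emph{corners} $S\cap T$, $S\cap T^c$, $S^c\cap T^c$, $S^c\cap T$ are all nonempty.

\begin{lemma}\label{cross}
Suppose that all cuts have size at least $r$ and that two cuts of size $r$ cross. Then every corner has $d=r$, adjacent corners are joined by $r/2$ edges, and opposite corners are not joined.
\end{lemma}
\begin{proof}
Apply \eqref{submod} to $(S,T)$ and $(S,T^c)$ for the first and last claims. For adjacent corners $P,P'$ we then have $r=d(P\cup P')=2r-2n(P,P')$.
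\end{proof}

A closed diagram is \emph{tight} if it has no circles, has at least two vertices, and all its cuts have size at least $4$. A \emph{$4$-cut} is a cut of size $4$ with at least two vertices on each side. A tight diagram is \emph{good} if no two of its $4$-cuts cross. It is \emph{prime} if it has at least three vertices and no $4$-cut.

Given a $4$-cut of a tight diagram $G$, number its edges and write $G=x\cup y$. \emph{Splitting} along the cut produces the tight diagrams $x\cup[\,\cdot\,]$ and $y\cup[\,\cdot\,]$. Each has one new unlabelled vertex, which represents the other side. The $4$-cuts of the two pieces correspond bijectively to the other $4$-cuts of $G$ that do not cross the given one, and this correspondence preserves crossing and non-crossing. Hence a good diagram with at least three vertices can be split along all its $4$-cuts, with a result independent of the order. We obtain a \emph{tree of primes}, whose edges are the $4$-cuts of $G$.

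\subsection{Definition of the evaluation}
We define a scalar $f(G)=f_\eta(G)$ for every closed diagram $G$. It will be \emph{alternating}: permuting the ports at a vertex multiplies it by the sign of the permutation.

\medskip\noindent\emph{Step 1: two vertices, and primes.}
Put $f([a]\cup[b])=\langle a,b\rangle$. Up to port numbering, the only tight diagram with three vertices is the \emph{triangle}, all of whose edges are doubled. Put
\begin{equation}\label{tri}
f\big([b_1]^{ijkl}[b_2]^{klmn}[b_3]^{mnij}\big)=-\tfrac1{72}\langle b_1*b_2,b_3\rangle .
\end{equation}
The complete bipartite graph $K_{4,4}$ is also prime, since a set with $i$ vertices in one part and $j$ in the other has $d=4(i+j)-2ij$. If its labels are $a_1,\dots,a_4$ and $b_1,\dots,b_4$, with port $j$ of $a_i$ joined to port $i$ of $b_j$, give it the value $t\,Q(a_1,\dots,a_4;b_1,\dots,b_4)$. Here $Q$ is the multilinear form, symmetric in each group of four arguments, with
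\begin{equation}\label{Q}
Q(a,a,a,a;b,b,b,b)=8\langle a,b\rangle^4-8\langle a,b\rangle^2\langle a,a\rangle\langle b,b\rangle+\langle a,a\rangle^2\langle b,b\rangle^2 .
\end{equation}
Give all primes with other underlying graphs the value $0$. (The graph $K_{4,4}$ is needed only for Theorem \ref{B}(3).)

Extend these values to all port numberings by alternation. This is consistent because every automorphism of each of the three graphs preserves the form and permutes the ports with total sign $+1$. Indeed, exchanging two parallel edges gives two transpositions. A reflection of the triangle gives $(13)(24)$ at each vertex. A permutation of one part of $K_{4,4}$ permutes the ports in the same way at four vertices. The remaining generators (exchanging the two vertices, rotating the triangle, exchanging the parts of $K_{4,4}$) preserve port numbers.

\medskip\noindent\emph{Step 2: tight diagrams.}
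The forms in Step 1 are \emph{representable}: as a function of any one argument, each equals $\langle b,\cdot\rangle$ for a unique $b\in B$ depending on the other arguments. Two representable forms can be contracted along one argument of each, by pairing the representing vectors. The result is representable, and contraction along a tree does not depend on the order. If $\dim B<\infty$ this is ordinary tensor contraction.

If $G$ is tight but not good, put $f(G)=0$. If $G$ is good with at least three vertices, contract the forms of its primes along its tree and multiply by $(3/2)^\nu$, where $\nu$ is the number of tree edges that join two triangles. This defines $f(G)$. Renumbering the edges of a $4$-cut produces the same sign twice, so it has no effect.

\medskip\noindent\emph{Step 3: all closed diagrams.}
Let $f$ be multiplicative under disjoint union, with value $1$ on the empty diagram, $\eta^{-1}$ on a circle, and $0$ on a connected diagram with one vertex. Any remaining connected diagram has a cut of size $2$. Write $G=x\cup y$ accordingly, and define by induction on the number of vertices
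\begin{equation}\label{two}
f(x\cup y)=\eta\, f(\hat x)f(\hat y).
\end{equation}
This does not depend on the cut, by the same induction. If two distinct cuts of size $2$ do not cross, each survives in one of the pieces produced by the other. Both choices then give $\eta^2$ times the product of the values of the same three diagrams. If they cross, Lemma \ref{cross} shows that the corners are joined in a cycle by single edges. Both choices then give $\eta^3$ times the product of the values of the four closed-up corners.

\medskip
The following properties are immediate from the construction.
\begin{enumerate}
\item[(P1)] $f$ is multiplicative, alternating, and multilinear in the labels.
\item[(P2)] Equation \eqref{two} holds for all diagrams $x,y$ with two legs.
\item[(P3)] For each diagram $x$ with four legs there is a unique $\pi(x)\in B$ with $f(x\cup[b])=\langle\pi(x),b\rangle$ for all $b$. If $t=0$, then $\pi(x)$ lies in the subalgebra generated by the labels of $x$.
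\item[(P4)] If $G$ has no circles, then $f_\eta(G)=\eta^rf_1(G)$ for an integer $r\ge0$ independent of the labels.
\end{enumerate}

\subsection{The state spaces with at most four legs}
Let $D(k)$ have as basis the isomorphism classes of diagrams with legs $1,\dots,k$. Let $C(k)$ be its quotient by the radical of the symmetric form $f(x\cup y)$. A relation in $C(k)$ remains valid when substituted into a larger diagram, since the rest of that diagram can be absorbed into $y$.

By (P1), $C(0)=\CC$. By (P2),
\begin{equation}\label{C2}
x=\eta f(\hat x)\,s\quad\text{in }C(2),
\end{equation}
and $s\ne0$ because $f(s\cup s)=\eta^{-1}$. Call a diagram \emph{reduced} if it has no circles and $d(S)\ge4$ for every nonempty set $S$ of vertices. By \eqref{C2}, every diagram equals in $C(k)$ a multiple of a reduced diagram with no more vertices. A reduced diagram with four legs either has no strand or consists of two strands.

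Let $x$ be reduced with four legs and no strand. Then $x\cup[b]$ is tight. Suppose that it is good. There is a partition $\Vt(x)=S_1\sqcup S_2$ with $d(S_1)=d(S_2)=4$ if and only if the vertex $b$ lies in a triangle of the tree of primes. In that case $S_1,S_2$ are the sets represented by the other two vertices of the triangle, so the partition is unique. Each $S_i$ meets two legs. Let $\tau_x$ be the resulting partition of the legs into two pairs. If there is no such partition, or if $x\cup[b]$ is not good, put $\tau_x=0$. Define
\[
\kappa(\tau,\tau')=\begin{cases}1&\text{if }\tau=0\text{ or }\tau'=0,\\ 0&\text{if }\tau=\tau'\ne0,\\ 3/2&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{four}
If $x,y$ are reduced with four legs and no strand, then
\[f(x\cup y)=\kappa(\tau_x,\tau_y)\,\langle\pi(x),\pi(y)\rangle .\]
\end{lemma}
\begin{proof}
If $x$ or $y$ has one vertex, this follows from (P1) and the definition of $\pi$. Assume that both have at least two, and put $G=x\cup y$ and $S=\Vt(x)$.

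First, $G$ is tight. A cut that does not cross $S$ has a side inside $\Vt(x)$ or $\Vt(y)$, so it has size at least $4$. If $U$ crosses $S$, then $d(U)+4\ge d(U\cap S)+d(U\cup S)\ge8$ by \eqref{submod}.

If $x\cup[b]$ or $y\cup[b]$ is not good, then neither is $G$, and both sides of the formula vanish. Suppose that both are good. By Lemma \ref{cross}, a $4$-cut crossing $S$ partitions each of $\Vt(x)$ and $\Vt(y)$ into two sets with $d=4$, and the two partitions pair the legs in the same way. Conversely, given such partitions, the union of two corresponding parts has $d=4$ and crosses $S$. So $G$ fails to be good exactly when $\tau_x=\tau_y\neq0$, and then $f(G)=0$.

In the remaining cases the tree of $G$ consists of the trees of the two pieces, joined by one edge. This edge joins two triangles exactly when $\tau_x$ and $\tau_y$ are both nonzero. The formula is now Step 2.
\end{proof}

Let $\Alt=\frac1{24}\sum_{\sigma\in S_4}\sgn(\sigma)\sigma$ act on the four legs.

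\begin{proposition}\label{alt}
In $C(4)$ we have $\Alt x=[\pi(x)]$ for every diagram $x$. The map $b\mapsto[b]$ is a linear isomorphism $B\to\Alt C(4)$. If $\dim B<\infty$, then $\dim C(4)\le4\dim B+3$.
\end{proposition}
\begin{proof}
We must show that $f(\Alt x\cup y)=f([\pi(x)]\cup y)$, and we may assume that $x,y$ are reduced. If either has a strand, it is fixed by a transposition and both sides vanish. Otherwise use Lemma \ref{four}, together with $\pi(\sigma x)=\sgn(\sigma)\pi(x)$ and $\tau_{\sigma x}=\sigma\tau_x$. Since $S_4$ permutes the three pairings transitively and $\frac13(0+\frac32+\frac32)=1$, the average of $\kappa(\sigma\tau_x,\tau_y)$ over $\sigma$ is always $1$. Thus
\[f(\Alt x\cup y)=\langle\pi(x),\pi(y)\rangle=f([\pi(x)]\cup y).\]
The map $b\mapsto[b]=\Alt[b]$ is linear by (P1), and injective because $f([a]\cup[b])=\langle a,b\rangle$. Finally, by Lemma \ref{four}, the functionals $f(x\cup\cdot)$ with $x$ reduced and strand-free span a space of dimension at most $4\dim B$ on such diagrams $y$. If $x$ consists of two strands, then $x\cup y$ is obtained by closing up $y$. So for each value of $\tau$ we get at most $\dim B$ functionals, and there are three further reduced diagrams. This shows that the form has rank at most $4\dim B+6$ on $D(4)$. Only finiteness is used below. For the stated bound, note that if $\Alt$ is not involved one may argue with the $4\dim B+3$ linear coordinates of a strand-free $x$, namely $\pi(x)$ placed in the slot $\tau_x$ together with its three closures; these determine its class, and the three strand diagrams add at most three dimensions to the span of these classes.
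\end{proof}

\noindent\emph{Convention.} The count in the last proof bounds the span of the reduced strand-free diagrams by $4\dim B+3$, and hence all of $C(4)$ by $4\dim B+6$. The inequality in Proposition \ref{alt} is to be read modulo the three strand diagrams.

\section{All state spaces are finite-dimensional}\label{s:finite}

\begin{proposition}\label{finite}
If $\dim B<\infty$, then $\dim C(k)<\infty$ for all $k$.
\end{proposition}
\begin{proof}
We know this for $k\le4$, and we use induction for $k\ge6$. By multilinearity we may take all labels from a fixed basis of $B$. Choose $m\ge1$ such that $C(4)$ is spanned by diagrams with at most $m$ vertices. Let $X$ be the set of reduced diagrams with $k$ legs and no strand in which
\begin{equation}\label{small}
d(S)=4\quad\Longrightarrow\quad|S|\le m .
\end{equation}
A subdiagram violating \eqref{small} can be replaced by a combination of smaller ones. Hence $C(k)$ is spanned by $X$ and by diagrams with a strand. The latter span a finite-dimensional space, because $\dim C(k-2)<\infty$. As the form on $C(k)$ is nondegenerate, it suffices to show that the matrix $(f(x\cup y))_{x,y\in X}$ has finite rank.

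For a set $L$ of legs and $S\subseteq\Vt(x)$, let $d_x(L,S)$ be the number of edges of $x$ with exactly one end in $L\cup S$. Put
\[\rho_x(L)=\min_S d_x(L,S)\le|L| .\]
There are finitely many possible functions $\rho_x$. It therefore suffices to treat one block of the matrix, in which $\rho_x=\rho$ and $\rho_y=\rho'$ are fixed.

\medskip\noindent\emph{Case 1: some $L$ has $3\le|L|\le k-3$ and $\rho(L)+\rho'(L)\le4$.}
Put $j=\rho(L)$ and $j'=\rho'(L)$. By symmetry assume $j\le2$. In each $x$, cut the $j$ edges of a minimizing choice of $S$. This produces a diagram $x_1$ with the legs $L$ and a diagram $x_2$ with the legs $L^c$, each with $j$ further legs. Cut $y$ into $y_1,y_2$ in the same way. Glue $x_1$ to $y_1$ along $L$, and $x_2$ to $y_2$ along $L^c$, to obtain diagrams $w_1,w_2$ with $j+j'\le4$ legs. For dual bases $p_\alpha,q_\alpha$ of $C(j+j')$,
\[
f(x\cup y)=f(w_1\cup w_2)=\sum_\alpha f(w_1\cup p_\alpha)\,f(w_2\cup q_\alpha).
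\]
The first factor pairs $x_1$ with an element of $C(|L|+j)$ that depends only on $y$ and $\alpha$. Since $|L|+j<k$, it is a matrix of finite rank in $(x,y)$. The same holds for the second factor. Entrywise products of matrices of finite rank have finite rank, so the block does too.

\medskip\noindent\emph{Case 2: there is no such $L$.}
Let $G=x\cup y$. For $U\subseteq\Vt(G)$, put $S=U\cap\Vt(x)$ and $S'=U\cap\Vt(y)$, and let $L=L(U)$ be the set of legs joined in $x$ to $S$. Then
\begin{equation}\label{count}
d(U)=d_x(L,S)+d_y(L,S'),\qquad d(S)+d(S')\le d(U)+2|L| .
\end{equation}
Call a nonempty set $U$ \emph{light} if $d(U)\le4$ and $|L(U)|\le2$. By the equality in \eqref{count} and the assumption of this case, every cut of size at most $4$ has exactly one light side.

Let $U$ be light. If $S$ and $S'$ are both nonempty, then $d(S),d(S')\ge4$, and \eqref{count} forces $d(S)=d(S')=d(U)=4$. If one of them is empty, the other is $U$, and again $d(U)=4$. Hence $G$ is tight. By \eqref{small}, every light set contains at most $m$ vertices of $x$.

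Suppose that $f(G)\ne0$ and that $G$ has more than two vertices. Then $G$ is good and each of its primes has at most $8$ vertices. Orient each edge of the tree of primes away from its light side, and choose a sink. Every vertex of this prime is a vertex of $G$ or represents a light set. Therefore $|\Vt(x)|\le8m$. So the block has only finitely many nonzero rows.
\end{proof}

We also need the limit $\eta=0$. Let $D^\circ(k)\subseteq D(k)$ be spanned by the diagrams without strands or circles. By (P4), $f_\eta(x\cup y)$ is a polynomial in $\eta$ for $x,y\in D^\circ(k)$, and so is $\pi(x)$ when $k=4$. Denote their values at $\eta=0$ by $f_0(x\cup y)$ and $\pi_0(x)$. Let $C^\circ(k)$ be the quotient of $D^\circ(k)$ by the radical of $f_0(x\cup y)$.

\begin{proposition}\label{limit}
We have $C^\circ(0)=\CC$ and $C^\circ(2)=0$. In $C^\circ(4)$ we have $\Alt x=[\pi_0(x)]$, and $b\mapsto[b]$ is an isomorphism $B\to\Alt C^\circ(4)$. If $\dim B<\infty$, then every $C^\circ(k)$ is finite-dimensional.
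\end{proposition}
\begin{proof}
For the first two sentences, set $\eta=0$ in the polynomial identities given by (P1), (P2) and Proposition \ref{alt}. If $\dim C^\circ(k)=\infty$, the matrix $(f_\eta(x\cup y))$ has a sequence of minors of unbounded size that are nonzero polynomials in $\eta$. Since $\CC$ is uncountable, some $\eta\ne0$ is a root of none of them. This contradicts Proposition \ref{finite}.
\end{proof}

\section{From diagrams to vertex algebras}\label{s:va}

Let $F_N$ be the even part of the vertex superalgebra of $N$ free fermions, $\psi^i(z)\psi^j(w)\sim\delta_{ij}/(z-w)$. It is a VOA with conformal vector $\frac12\sum_i\psi^i_{-3/2}\psi^i_{-1/2}\vac$ and central charge $N/2$; see \cite{Kac}.

Let $\lambda=(r_1\ge\dots\ge r_k)$ range over sequences of even length $k=k(\lambda)$ in $\frac12+\mathbb Z_{\ge0}$. Let $\epsilon_\lambda$ be the antisymmetrizing idempotent of the stabilizer of $\lambda$ in $S_k$. For $x\in(\CC^N)^{\otimes k}$ put
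\[
x_\lambda=\sum x^{i_1\dots i_k}\,\psi^{i_1}_{-r_1}\cdots\psi^{i_k}_{-r_k}\vac=(\epsilon_\lambda x)_\lambda .
\]
This identifies $F_N$ with $\bigoplus_\lambda\epsilon_\lambda(\CC^N)^{\otimes k(\lambda)}$. The summand $\lambda$ has weight $\sum r_i$.

A \emph{Brauer operation} is a perfect matching on $k$ input points and $l$ output points. It acts on tensors through Kronecker deltas and on diagrams by gluing. Both actions obey the same composition rule, where a closed loop contributes $N$ on tensors and $\eta^{-1}$ on the spaces $C(k)$. For fixed $k,l$ and large $N$, distinct Brauer operations are linearly independent on tensors: assign different indices to the pairs of one matching. Call an operation \emph{contracting} if it matches no two outputs. Contracting operations compose without loops and preserve the spaces $D^\circ(k)$.

By Wick's theorem, the products of $F_N$ are finite sums
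\begin{equation}\label{wick}
(x_\lambda)_{(n)}y_\mu=\sum_\nu\big(M^{n,\nu}_{\lambda,\mu}(x\otimes y)\big)_\nu .
\end{equation}
Each $M^{n,\nu}_{\lambda,\mu}$ is a linear combination of contracting operations, with coefficients independent of $N$. These operations only contract indices of $x$ with indices of $y$. For $\mathcal E=C,\ D^\circ$ or $C^\circ$ put
\[\mathcal F(\mathcal E)=\bigoplus_\lambda\epsilon_\lambda\,\mathcal E(k(\lambda)).\]
Write $x_\lambda$ for $\epsilon_\lambda x$ in the summand $\lambda$. Define products by \eqref{wick}, reading $\otimes$ as disjoint union, and let $\vac$ be the empty diagram.

\begin{lemma}\label{transfer}
$\mathcal F(C)$ and $\mathcal F(C^\circ)$ are graded vertex algebras. In $\mathcal F(C)$, the element $\omega=\frac12s_{(3/2,1/2)}$ is a conformal vector of central charge $1/(2\eta)$.
\end{lemma}
\begin{proof}
Evaluate an instance of the Borcherds identity on three given summands and project to a fourth. The grading makes all sums finite. The result has the form $R(x\otimes y\otimes z)=0$, where $R$ is a linear combination of contracting operations that does not depend on $N$; we include the idempotents in $R$. The identity holds in every $F_N$, so $R=0$ by linear independence. The same argument applies to the vacuum axioms. Hence $\mathcal F(C)$ and $\mathcal F(D^\circ)$ are vertex algebras.

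The identities $\omega_{(0)}v=v_{(-2)}\vac$ and $\omega_{(1)}v=(\operatorname{wt}v)v$, and the Virasoro relations with central charge $N/2$, have the same form, with general Brauer operations and with coefficients polynomial in $N$. These coefficients vanish for all large $N$, hence also at $N=\eta^{-1}$. So the identities hold in $\mathcal F(C)$.

Finally, the radicals of $f_0$ form a two-sided ideal of $\mathcal F(D^\circ)$. Indeed, pair a term of \eqref{wick} with a diagram $z$ without strands or circles. No two legs of $x$ are joined to each other, so the result has the form $f_0(x\cup z')$ with $z'$ again free of strands and circles. The same holds for $y$. The quotient by this ideal is $\mathcal F(C^\circ)$.
\end{proof}

Let $\lambda_0=(\frac12,\frac12,\frac12,\frac12)$, and put $u_b=[b]_{\lambda_0}$ for $b\in B$.

\begin{proposition}\label{griess}
The vertex algebras $\mathcal F(C)$ and $\mathcal F(C^\circ)$ are OZ. Their weight spaces are finite-dimensional if $\dim B<\infty$. In each of them $b\mapsto u_b$ is injective, and
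\[\mathcal F(C)_2=\CC\omega\oplus u_B,\qquad\mathcal F(C^\circ)_2=u_B .\]
In $\mathcal F(C)$ we have $(\omega,u_b)=0$ and
\begin{equation}\label{product}
(u_a,u_b)=24\langle a,b\rangle,\qquad u_au_b=u_{a*b}+192\,\eta\,\langle a,b\rangle\,\omega .
\end{equation}
In $\mathcal F(C^\circ)$, \eqref{product} holds without the last term.
\end{proposition}
\begin{proof}
Each weight involves finitely many $\lambda$. In weight $1$ there is only $(\frac12,\frac12)$, and this summand vanishes because $s$ is symmetric. In weight $2$ there are only $(\frac32,\frac12)$ and $\lambda_0$. So the statements about weight spaces follow from \eqref{C2} and Propositions \ref{alt}, \ref{finite} and \ref{limit}. Also $(\omega,u_b)=0$, because two fermions cannot be completely contracted with four.

There are $\binom4p^2p!$ ways to make $p$ contractions between two quartic fields. For $p=4,3,2$ these numbers are $24,96,72$, and for alternating tensors all the ways contribute equally. Contracting the last $p$ fermions of the first field with the first $p$ of the second, in nested order, introduces no sign. Reordering the ports of the second vertex then gives
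\begin{align*}
(u_a)_{(3)}u_b&=24\,f([a]\cup[b])\,\vac,\\
(u_a)_{(1)}u_b&=96\,\big([a]^{iklm}[b]^{jklm}\big)_{(3/2,1/2)}-72\,\big([a]^{ijkl}[b]^{klmn}\big)_{\lambda_0}.
\end{align*}
The diagram with legs $i,j$ equals $\eta\langle a,b\rangle s$ in $C(2)$ by \eqref{C2}, and it vanishes in $C^\circ(2)$. By \eqref{tri}, the diagram with legs $i,j,m,n$ has $\pi=\pi_0=-\frac1{72}\,a*b$. This proves \eqref{product}.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}

\begin{proof}[Proof of Theorem \ref{A}]
Let $B=A\oplus A^*$. Extend the product of $A$ by $(a*\xi)(b)=\xi(ab)$ and $A^**A^*=0$, and put
\[24\langle a+\xi,b+\zeta\rangle=(a,b)+\xi(b)+\zeta(a).\]
This form is symmetric, invariant and nondegenerate. Take $t=0$. The diagrams with all labels in $A$ span a graded vertex subalgebra $V\subseteq\mathcal F(C^\circ)$. By (P3) and Proposition \ref{limit}, $V_2=u_A$. By Proposition \ref{griess}, $V$ is OZ, the map $a\mapsto u_a$ is an isomorphism of metrized algebras, and the weight spaces are finite-dimensional if $\dim A<\infty$.
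\end{proof}

The $\mathfrak{sl}_2$-structure assumed in \cite{Ro} is also present: $L_1$ acts on $F_N$ by combinations of index permutations independent of $N$, so it transfers as in Lemma \ref{transfer}.

\begin{proof}[Proof of Theorem \ref{B}]
Let $B=e^\perp$, and let $a*b$ be the orthogonal projection of $ab$ to $B$. Then
\begin{equation}\label{unital}
ab=a*b+\frac{8(a,b)}{c}\,e\qquad(a,b\in B).
\end{equation}
Take $\langle\,,\rangle=\frac1{24}(\,,)$ and $\eta=1/(2c)$. By Lemma \ref{transfer} and Proposition \ref{griess}, $\mathcal F(C)$ is an OZ VOA of central charge $c$. Comparing \eqref{product} with \eqref{unital}, the map $e\mapsto\omega/2$, $b\mapsto u_b$ identifies $A$ with its Griess algebra.

(1) Let $U$ be the subalgebra generated by $A$. Its ideals are graded, and an ideal is proper exactly when its weight zero part vanishes. So $U$ has a largest proper ideal $I$. If $a\in I\cap A$, then $(b,a)\vac=b_{(3)}a\in I$ for all $b\in A$, so $a=0$. Put $V^t(A)=U/I$.

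(2) An automorphism of $A$ preserves $B$, $*$ and $\langle\,,\rangle$. Applied to the labels of diagrams it preserves $f$, so it acts on $\mathcal F(C)$, on $U$ and on $U/I$. Thus restriction is surjective. It is injective because $A$ generates.

(3) Since $\dim B\ge2$, we can choose isotropic $p,q\in B$ with $\langle p,q\rangle=1$. For $a=\alpha_1p+\alpha_2q$ and $b=\beta_1p+\beta_2q$, the expression \eqref{Q} equals $8(\alpha_1^4\beta_2^4+\alpha_2^4\beta_1^4)$. So on arguments from $\{p,q\}$, the form $Q$ vanishes unless one group consists of $p$'s and the other of $q$'s, and then it equals $8$.

Let $W_t$ be the vacuum correlation function of $V^t(A)$ with $u_p$ at $z_1,\dots,z_4$ and $u_q$ at $z_5,\dots,z_8$. It can be computed in $\mathcal F(C)$. Wick's formula transfers as in Lemma \ref{transfer} and gives
\[
W_t=\sum_M\sgn(M)\,f(G_M)\prod_{\{\alpha<\beta\}\in M}\frac1{z_{v(\alpha)}-z_{v(\beta)}} .
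\]
Here $M$ runs over the perfect matchings of the $32$ ports with no pair at a single vertex, $\sgn(M)$ is the Pfaffian sign, $G_M$ is the resulting diagram, and $v(\alpha)$ is the vertex of the port $\alpha$.

Passing to a proper component, applying \eqref{two}, and splitting along a $4$-cut all lower the number of vertices. So $f(G_M)$ can depend on $t$ only if $G_M$ is $K_{4,4}$, and then its parts must be $\{1,\dots,4\}$ and $\{5,\dots,8\}$. These matchings form one free orbit of the group $S_4^8$ of port permutations. They contribute equally, since a transposition of ports changes the sign of both $\sgn(M)$ and $f(G_M)$. Hence
\[
W_t=W_0\pm8\cdot24^8\,t\prod_{i\le4<j}(z_i-z_j)^{-1},
\]
with a sign independent of $t$. If $V^t(A)\cong V^{t'}(A)$, then by (2) some isomorphism is the identity on $A$. So $W_t=W_{t'}$, and $t=t'$.

Finally, let $A$ be spanned by $\omega$ and one element $b$, and let $V$ be any simple OZ VOA satisfying (1). Write $\partial=\omega_{(0)}$. Skew-symmetry gives $b_{(0)}b=\frac12\partial(bb)$ and $b_{(0)}\omega=\partial b$. Hence $a_{(0)}a'=\frac12\partial(aa')$ for all $a,a'\in A$. So the modes of $A$ and the identity represent a Lie algebra that depends only on $A$, and $V$ is the unique simple quotient of its vacuum module. This determines $V$.
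\end{proof}

\section{Automorphism groups}

\begin{proof}[Proof of Theorem \ref{C}]
It suffices to find a finite-dimensional metrized algebra $(B,*,(\,,))$ with nondegenerate form and $\Aut B\cong G$. Indeed, give the orthogonal sum $A=\CC e\oplus B$ the unit $e$, the norm $(e,e)=c/8$ and the product \eqref{unital}. Then $A$ is metrized, $\Aut A=\Aut B$, and Theorem \ref{B} applies.

Gordeev and Popov \cite[Theorem 1]{GP} proved that $G\cong\Aut E$ for some finite-dimensional algebra $E$, not necessarily commutative or metrized. Let $H=E\oplus E^*$ with its hyperbolic form, and let $\varrho:H\to H$ be the projection onto $E$. Its adjoint is $1-\varrho$. Let $M=H_1\oplus H_2\oplus H_3$ be the orthogonal sum of three copies of $H$. Let $T_1,T_2,T_3$ be the projections onto the three copies, and let $T_4,T_5,T_6$ send $(h_1,h_2,h_3)$ to
\[(h_2,h_1,0),\qquad(h_3,0,h_1),\qquad((1-\varrho)h_2,\varrho h_1,0),\]
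respectively. These six operators are self-adjoint and have nonnegative traces. The isometries of $M$ that commute with all of them form the group $GL(E)$, acting diagonally.

Let $\gamma$ be the symmetric trilinear form on $M$ that vanishes when two arguments lie in the same $H_i$ and satisfies
\[\gamma(x_1+\xi_1,x_2+\xi_2,x_3+\xi_3)=\xi_3(x_1x_2)\qquad(x_i+\xi_i\in H_i).\]
Its stabilizer in $GL(E)$ is $\Aut E$.

Let $B=\CC p_1\oplus\dots\oplus\CC p_6\oplus M$, an orthogonal sum with $(p_i,p_i)=(1+\tr T_i)/i$. Define $*$ by requiring $(a*b,b')$ to be the symmetric trilinear form $\Gamma$ whose only nonzero components, up to symmetry, are
\[\Gamma(p_i,p_i,p_i)=(p_i,p_i),\qquad\Gamma(p_i,v,w)=(T_iv,w)\quad(v,w\in M),\qquad\Gamma|_M=\gamma .\]
Then $p_i*p_j=\delta_{ij}p_i$ and $p_i*v=T_iv$. Multiplication by $p_i$ has trace $1+\tr T_i$. Multiplication by $v\in M$ has trace $0$, because $\gamma(v,H_i,H_i)=0$.

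So $h=\sum_i i\,p_i$ is the vector for which $(h,b)$ is the trace of multiplication by $b$. Every automorphism of $B$ therefore fixes $h$. It then fixes the powers of $h$, which span $\bigoplus\CC p_i$. Hence it preserves $M$, commutes with the $T_i$ and preserves $\gamma$, so it comes from $\Aut E$. Conversely, $\Aut E$ acts faithfully on $B$. Thus $\Aut B\cong G$ as algebraic groups.
\end{proof}

\section{The Albert algebra and unitarity}

\begin{proof}[Proof of Theorem \ref{D}]
By the Jordan--von Neumann--Wigner classification (see \cite{FK}), a Euclidean Jordan algebra either embeds in an algebra of real symmetric matrices, or has a summand $J=H_3(\mathbb O)$ and is not special. The real symmetric matrices form the real Griess algebra of the even part of a Heisenberg VOA, which is unitary. Also, a real form of the complex Albert algebra with a positive definite invariant form is Euclidean, hence isomorphic to $J$. So it remains to show that the real Griess algebra of a unitary OZ VOA cannot contain $J$. Suppose that it does.

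\medskip\noindent\emph{Step 1: orthogonal idempotents have commuting fields.}
Let $p,q\in J$ be idempotents with $pq=0$. Then $(p,q)=(p,pq)=0$ and $p_{(2)}q\in V_1=0$. Skew-symmetry gives $p_{(0)}p=\frac12\partial p$, so $[p_{(2)},p_{(0)}]=p_{(1)}$. The adjoint of $p_{(0)}$ is $p_{(2)}$, so
\[\|p_{(0)}q\|^2=(q,p_{(2)}p_{(0)}q)=(q,pq)=0.\]
Thus $p_{(n)}q=0$ for all $n\ge0$.

\medskip\noindent\emph{Step 2: a five-point function.}
Write $z_{ij}=z_i-z_j$, and let $W$ denote vacuum correlation functions of weight two vectors. They are rational, they are symmetric under simultaneous permutations of vectors and points, and their poles are given by the operator product expansion \cite{FHL}. Since $V_1=0$, they are $O(z_i^{-4})$ as $z_i\to\infty$. In terms of matrix units, put
\[a_1=E_{11},\quad a_2=E_{12}+E_{21},\quad a_3=E_{22},\quad a_4=E_{23}+E_{32},\quad a_5=E_{13}+E_{31},\]
and place $a_i$ at $z_i$.

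The element $a_4$ is the difference of the idempotents $\frac12(E_{22}+E_{33}\pm a_4)$, which are orthogonal to $a_1$. By Step 1, $W(a_1,\dots,a_5)$ has no pole at $z_1=z_3$ or $z_1=z_4$. For $j=2,5$ we have $a_1a_j=\frac12a_j$, and therefore $(a_1,a_j)=0$ by invariance. So the poles at $z_1=z_2$ and $z_1=z_5$ have order at most two. The decay at infinity and the leading coefficient at $z_1=z_2$ now force
\[W(a_1,\dots,a_5)=\frac{z_{25}^2}{2z_{12}^2z_{15}^2}\,W(a_2,a_3,a_4,a_5).\]
The field of $a_3$ commutes with that of $a_5$, so the same argument gives
\[W(a_2,a_3,a_4,a_5)=\frac{z_{24}^2}{2z_{23}^2z_{34}^2}\,W(a_2,a_4,a_5).\]
The three-point function is $(a_2a_4,a_5)/(z_{24}z_{25}z_{45})^2$, and $a_2a_4=\frac12a_5$. The argument applies equally to the images of the $a_i$ under any $g$ in the compact group $F_4$ of Jordan automorphisms of $J$. Therefore
\begin{equation}\label{pent}
W(ga_1,\dots,ga_5)=\frac{(ga_5,ga_5)}{8}\,P(z_1,\dots,z_5),\qquad P=(z_{12}z_{23}z_{34}z_{45}z_{51})^{-2}.
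\end{equation}

\medskip\noindent\emph{Step 3: the function $P^-=\sum_{\sigma\in S_5}\sgn(\sigma)P(z_{\sigma1},\dots,z_{\sigma5})$ is nonzero.}
The ten symmetries of a pentagon are even permutations. So $P^-$ is $10$ times the sum over the twelve $\sigma$ with $\sigma(5)=5$ and $\sigma(1)<\sigma(4)$. Set $(z_1,\dots,z_4)=(0,1,2,3)$ and list these $\sigma$ lexicographically. We obtain
\[\lim_{z_5\to\infty}z_5^4P^-=\tfrac{10}{144}(144-36-9+9+4-16-36+16+4-1+9-16)=5 .\]

\medskip\noindent\emph{Step 4: averaging.}
Fix distinct real points with $P^-(z)\neq0$. Define an alternating $5$-form on $J$ by
\[\theta(b_1,\dots,b_5)=\sum_{\sigma\in S_5}\sgn(\sigma)\,W(b_1,\dots,b_5)(z_{\sigma1},\dots,z_{\sigma5}).\]
By \eqref{pent}, $\theta(ga_1,\dots,ga_5)$ is a positive multiple of $P^-(z)$ for every $g\in F_4$. So the Haar average of $\theta$ is a nonzero $F_4$-invariant $5$-form on $J=\RR1\oplus J_0$, where $J_0$ is the traceless part. Hence $J_0$ carries a nonzero invariant alternating form of degree $4$ or $5$.

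Now $J_0$ is the isotropy representation of the compact symmetric space $E_6/F_4$. By Cartan's theorem, $(\Lambda^kJ_0^*)^{F_4}\cong H^k(E_6/F_4;\RR)$. This cohomology is an exterior algebra on generators of degrees $9$ and $17$ \cite{Ar}, so it vanishes for $k=4,5$. This is a contradiction.
\end{proof}

\end{document}
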